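\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{propA}{Proposition A}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\newtheorem*{notation}{Notation and terminology}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title[Homology of solvable groups]{The homology of solvable groups of infinite rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Kan--Thurston theorem for finitely generated solvable groups. Let $X$ be a countable connected complex with finitely generated solvable fundamental group and only finitely many nontrivial homotopy groups. Then the product of $X$ with the $3$-torus has the homology, in all degrees, of a finitely generated solvable group. If finite generation is not required, a circle can replace the torus. The construction starts from a solvable group of finite rank with a cyclic module that is a rational vector space. The same method embeds every countable solvable group in a finitely generated solvable group with the homology of the $3$-torus.
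\end{abstract}

\maketitle

\section{Introduction}

This paper asks how complicated the homology of a solvable group can be when its rank is not assumed to be finite. D.~Kan and W.~Thurston \cite{KT} proved that every connected space has the homology of some group, and we obtain a theorem of that kind for finitely generated solvable groups. To state it, let $X$ be a connected CW complex with fundamental group $\pi$, and let $\T^k$ be the $k$-torus. We say that a group $G$ \emph{models} $X\times\T^k$ if there is a map
\[K(G,1)\longrightarrow X\times\T^k\]
that is surjective on fundamental groups and induces isomorphisms on homology, in all degrees, with coefficients in every $\Z\pi$-module. Such a map also induces isomorphisms on cohomology with these coefficients, compatibly with cup products and cohomology operations.

\begin{thmA}
Let $X$ be a connected CW complex with finitely generated fundamental group $\pi$. Assume that the groups $\pi_2(X),\pi_3(X),\dots$ are countable and that at most $r$ of them are nontrivial, where $r<\infty$. Then $X\times\T^3$ is modelled by a finitely generated group $G$ such that the kernel of $G\to\pi$ is solvable of derived length at most $r+6$. If $\pi_n(X)$ is torsion-free for every $n\geq1$, then $G$ can be chosen torsion-free.
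\end{thmA}

In particular, $G$ is solvable whenever $\pi$ is. Since a nontrivial solvable group has nontrivial first homology, some factor such as the torus is unavoidable. One circle is enough if we give up finite generation.

\begin{thmB}
Let $X$ be a connected CW complex with fundamental group $\pi$ and at most $r$ nontrivial higher homotopy groups, where $r<\infty$. Then $X\times\T^1$ is modelled by a group $G$ such that the kernel of $G\to\pi$ is solvable of derived length at most $r+3$.
\end{thmB}

The groups in these theorems are in general very different from those of finite rank. A solvable group of finite rank has finite cohomology groups with coefficients in any finite module, and P.~Kropholler and K.~Lorensen \cite{KL} proved, in the virtually torsion-free case, that the same holds for a large class of torsion-free modules. Conversely, homological finiteness tends to force finite rank. Kropholler \cite{Kr} showed that this happens for solvable groups of type ${\rm FP}_\infty$. For metabelian groups, trivial coefficients already suffice.

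\begin{proposition}[Groves \cite{Gr} for split extensions, Kochloukova \cite{Ko} in general]\label{GK}
If $G$ is a finitely generated metabelian group and $H_n(G,\Z)$ is finitely generated for all $n$, then $G$ has finite rank.
\end{proposition}

To prove Theorem A we must first escape from this phenomenon, and that is the business of Section 2. The way out is a module of a kind that P.~Hall \cite{Ha} showed cannot exist over a polycyclic group.

\begin{propA}
There are a finitely generated torsion-free solvable group $\Gamma$ of finite rank and a cyclic $\Z\Gamma$-module $L$ whose additive group is an infinite-dimensional rational vector space, such that $L\rtimes\Gamma$ has the integral homology of $\T^3$. Moreover, $\Gamma$ has a simple module whose additive group is a rational vector space.
\end{propA}

Thus Proposition \ref{GK} does not extend to solvable groups. Nor does Hall's theorem that simple modules over polycyclic groups are torsion extend to finitely generated solvable groups of finite rank. Hall's own divisible modules in \cite{Ha} are modules over groups of infinite rank. His stronger theorem on the additive structure of finitely generated modules was already known to fail for every solvable group that is not polycyclic \cite{KL2}.

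Section 3 contains two vanishing theorems. They provide a supply of modules that are invisible to homology, that contain any prescribed module, and that can be taken to be cyclic. In Section 4 we use these modules to push the higher homotopy groups of a space down, one dimension at a time, into its fundamental group. This proves Theorems A and B. It also yields a solvable counterpart of the theorem of G.~Baumslag, E.~Dyer and A.~Heller \cite{BDH} that every group embeds in an acyclic group.

\begin{thmC}
Every solvable group $S$ of derived length $l$ embeds in a solvable group of derived length at most $l+3$ with the integral homology of a circle. If $S$ is countable, then it also embeds in a finitely generated solvable group of derived length at most $l+6$ with the integral homology of $\T^3$.
\end{thmC}

The plan of letting homologically trivial groups stand in for contractible spaces is that of \cite{KT} and \cite{BDH}. Their acyclic groups are perfect, as are the amenable acyclic groups of \cite{CHS}, so none of them can be used here. For a different way in which the homology of solvable groups is wild, see the work of V.~Ionin and R.~Mikhailov \cite{IM} on localization towers. Other borrowed ideas are credited where they occur.

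Our results stop short of a full solvable Kan--Thurston theorem in one respect. For a space with infinitely many nontrivial homotopy groups, they realize the homology only up to an arbitrary finite degree (Corollary \ref{range}). We do not know, for instance, whether $(S^2\vee S^2)\times\T^k$ is modelled by a solvable group for some $k$.

We end the introduction with our conventions and three standard facts.

\begin{notation}
As in \cite{KL}, \emph{finite rank} means finite abelian section rank. Spaces have the homotopy type of CW complexes. Homology has integer coefficients unless others are displayed, and $H_*=0$ includes degree zero.

A map $F$ between abelian groups is \emph{polynomial of degree at most $q$} if
$\Delta_{u_0}\cdots\Delta_{u_q}F=0$ for all $u_0,\dots,u_q$, where $\Delta_uF(v)=F(v+u)-F(v)$. A functor $\Phi$ from abelian groups to abelian groups is \emph{polynomial} if, for some $q$, all the maps $\Hom(A,A')\to\Hom(\Phi(A),\Phi(A'))$ are polynomial of degree at most $q$. Equivalently, the cross-effect of $\Phi$ in $q+1$ variables vanishes \cite[\S\S8--9]{EM}.

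We abbreviate Lyndon--Hochschild--Serre to LHS.
\end{notation}

Parts (i) and (ii) below may be found in \cite[III.8, V.6]{Br}. Part (iii) comes from the Cartan--Leray spectral sequence of the universal cover and the Hurewicz theorem.

\begin{proposition}\label{std}
{\rm (i)} Let $Q$ be an abelian group and $V$ a $\Z Q$-module. Each element of $\Z Q$ acts on $H_*(Q,V)$ as multiplication by its augmentation. Hence $H_*(Q,V)=0$ if $g-1$ is bijective on $V$ for some $g\in Q$, or if every finite subset of $V$ is annihilated by an element of augmentation $1$.

{\rm (ii)} If $A$ is a torsion-free abelian group, then $H_q(A)\cong\bigwedge^qA$, naturally in $A$.

{\rm (iii)} Let $n\geq2$, and let $Y$ be a connected space with fundamental group $G$ such that $\pi_i(Y)=0$ for $1<i<n$. There is an exact sequence
\[H^n(Y,V)\longrightarrow\Hom_{\Z G}(\pi_n(Y),V)\longrightarrow H^{n+1}(G,V),\]
natural in the $\Z G$-module $V$.
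\end{proposition}

\section{A divisible module}

In this section we prove Proposition A and construct the two groups on which the later arguments are based.

Put $R=\Z[1/6]$, and let $U$ be the Heisenberg group over $R$. This is the set $R^3$ with the multiplication
\[(x,y,c)(x',y',c')=(x+x',\,y+y',\,c+c'+xy').\]
For units $\alpha,\beta$ of $R$, let $\delta(\alpha,\beta)$ be the automorphism $(x,y,c)\mapsto(\alpha x,\beta y,\alpha\beta c)$. Define
\[\Gamma=U\rtimes\langle d,e,z\rangle,\]
where $\langle d,e,z\rangle$ is free abelian of rank three, $d$ acts as $\delta(1/2,2)$, $e$ acts as $\delta(6,1/3)$, and $z$ acts trivially. Then $\Gamma$ is torsion-free and solvable, of finite rank and derived length three.

\begin{lemma}\label{gamma}
The group $\Gamma$ is finitely generated, and the projection $\Gamma\to\Z^3$ induces an isomorphism on integral homology.
\end{lemma}

\begin{proof}
The conjugates of $(1,0,0)$ and $(0,1,0)$ under $\langle d,e\rangle$ generate the first two coordinate axes of $U$, and their commutators generate the third. This proves the first assertion.

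In the LHS spectral sequence of the central extension $R\to U\to R^2$, the only differential that can be nonzero is the commutator map $\bigwedge^2(R^2)\to R$, which is an isomorphism. Hence $H_1(U)\cong H_2(U)\cong R^2$ and $H_3(U)\cong R$, and the higher homology vanishes. On these three groups $\delta(\alpha,\beta)$ acts diagonally, with entries $(\alpha,\beta)$, $(\alpha^2\beta,\alpha\beta^2)$ and $\alpha^2\beta^2$, respectively. So $d$ acts on $H_1(U)$ and $H_2(U)$ with entries $(1/2,2)$, while $e$ acts on $H_3(U)$ as $4$. As $-1/2$, $1$ and $3$ are units of $R$, Proposition \ref{std}(i) gives $H_*(\Z^3,H_q(U))=0$ for $q>0$. The second assertion follows.
\end{proof}

The module $L$ will be generated by a self-similar sequence that contains a copy of each of its own submultiples. The operators that extract these copies are the adjoints of the two isometries in a standard representation of the Cuntz algebra \cite{Cu}.

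\begin{lemma}\label{module}
There are a cyclic $\Z\Gamma$-module $L$ and an alternating biadditive map $\varphi:L\times L\to\mathbb R$ with the following properties.

{\rm (i)} The additive group of $L$ is an infinite-dimensional rational vector space, on which $z$ acts as multiplication by $2$.

{\rm (ii)} The map $\varphi$ is invariant under $U\rtimes\langle d,e\rangle$.

{\rm (iii)} The values of $\varphi$ generate an infinite-dimensional rational subspace of $\mathbb R$.
\end{lemma}

\begin{proof}
The formulas
\[\bigl((x,y,c)f\bigr)(u)=\exp\bigl(2\pi i(c+yu)\bigr)f(u+x),\qquad (df)(u)=f(2u)\]
define a unitary representation of $U\rtimes\langle d\rangle$ on $\ell^2(R)$. Induce it to $U\rtimes\langle d,e\rangle$, and let $z$ act as multiplication by $2$. This gives a $\Z\Gamma$-module $\mathcal H=\bigoplus_{j\in\Z}e^j\ell^2(R)$. Declaring the summands to be orthogonal, we obtain an inner product on $\mathcal H$ that is invariant under $U\rtimes\langle d,e\rangle$.

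Define a function $a$ on $R$, vanishing outside the nonnegative integers, by the recursion
\[a(0)=1,\qquad a\bigl(2^m(2u+1)\bigr)=\frac{a(u)}{m+2}\quad(m,u=0,1,2,\dots).\]
The partial sums $s_n=\sum_{u=0}^na(u)^2$ satisfy $s_n\leq1+\lambda s_n$, where $\lambda=\sum_{m\geq0}(m+2)^{-2}<1$. Therefore $a\in\ell^2(R)$. Let $L$ be the $\Z\Gamma$-submodule of $\mathcal H$ generated by $a$.

Consider the element $E=z^{-1}d\,\bigl(1+(0,\tfrac12,0)\bigr)$ of $\Z\Gamma$. If $f$ is supported on $\Z$, then $(0,\tfrac12,0)$ multiplies $f(u)$ by $(-1)^u$. Hence $Ef$ is again supported on $\Z$, and $(Ef)(u)=f(2u)$ for $u\in\Z$. It follows that
\[E\cdot(1,0,0)\cdot E^m\,a=\frac{a}{m+2}\qquad(m\geq0).\]
Thus $L$ contains $\Q a$, and so $L=\Q\Gamma a$ is a rational vector space. Its dimension is infinite, since it contains $\exp(2\pi ic)a$ for every $c\in R$.

Let $\varphi(v,w)$ be the imaginary part of $\langle v,w\rangle$. This form is alternating and $\Q$-bilinear, and it satisfies (ii). The additive group generated by its values is a rational vector space containing
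\[\varphi\bigl((0,0,c)a,a\bigr)=\|a\|^2\sin2\pi c\]
for all $c\in R$. The algebraic numbers $\sin(2\pi/2^n)$ have unbounded degree, which gives (iii).
\end{proof}

\begin{proof}[{\bf Proof of Proposition A}]
Take $\Gamma$ and $L$ as above. For $q>0$, the central element $z$ acts on the rational vector space $H_q(L)$ as multiplication by $2^q$. Hence $H_*(\langle z\rangle,H_q(L))=0$, and therefore $H_*(\Gamma,H_q(L))=0$. By Lemma \ref{gamma}, $L\rtimes\Gamma$ has the homology of $\T^3$.

Being cyclic and nonzero, $L$ has a simple quotient, and this quotient is divisible. A simple module with an element of prime order $p$ has exponent $p$, so it cannot be divisible. The quotient is therefore torsion-free.
\end{proof}

What we need later is a homology torus with a large normal subgroup on which it acts by scalars.

\begin{definition}
A \emph{base group} is a countable torsion-free solvable group $\Lambda$ together with the following data.

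(i) An epimorphism $\Lambda\to\Z^k$, with $k\geq1$, that induces an isomorphism on integral homology.

(ii) A normal subgroup $D$, contained in the kernel of this epimorphism, that is an infinite-dimensional rational vector space on which every element of $\Lambda$ acts as multiplication by $2^j$ for some $j\in\Z$.
\end{definition}

\begin{lemma}\label{base}
{\rm (i)} There is a metabelian base group $\Lambda_1$ with $k=1$.

{\rm (ii)} There is a finitely generated base group $\Lambda_3$ with $k=3$ and derived length at most five.
\end{lemma}

\begin{proof}
(i) Let $D$ be a rational vector space of countably infinite dimension, and set $\Lambda_1=D\rtimes\langle t\rangle$, where $t$ acts as multiplication by $2$. Then $t-1$ is bijective on $H_q(D)$ for $q>0$, so $\Lambda_1\to\langle t\rangle$ induces an isomorphism on homology.

(ii) Let $D$ be the subspace of $\mathbb R$ in Lemma \ref{module}(iii). Make $N=L\times D$ into a torsion-free nilpotent group of class two by the rule
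\[(v,s)(w,t)=\bigl(v+w,\;s+t+\varphi(v,w)\bigr).\]
Let $g\in U\rtimes\langle d,e\rangle$ act on $N$ by $(v,s)\mapsto(gv,s)$, and let $z$ act by $(v,s)\mapsto(2v,4s)$. Put $\Lambda_3=N\rtimes\Gamma$.

The $\Gamma$-conjugates of $(a,0)$ generate $N$ modulo its central subgroup $D$. The commutator of $(v,s)$ and $(w,t)$ is $(0,2\varphi(v,w))$, so $D$ is the derived subgroup of $N$. Hence these conjugates generate $N$, and $\Lambda_3$ is finitely generated.

In the LHS spectral sequence of $D\to N\to L$, the term $E^2_{pq}=\bigwedge^pL\otimes\bigwedge^qD$ is a rational vector space for $p+q>0$, and $z$ acts on it as $2^{p+2q}$. The same is then true of $E^\infty_{pq}$. Thus $z-1$ is bijective on $H_n(N)$ for $n>0$, whence $H_*(\Gamma,H_n(N))=0$. Lemma \ref{gamma} completes the proof.
\end{proof}

\section{Two vanishing theorems}

Throughout this section $\Lambda$ is a base group. We first construct a $\Z\Lambda$-module $B$ that does not contribute to homology, although it has many homomorphisms onto $\Z$. We then use those homomorphisms to kill the homology of other modules.

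Let $\overline\Z$ be the ring of all algebraic integers and $\mathcal O$ the subring generated by its units. The unit group of $\overline\Z$ is countable and divisible, so there is an epimorphism $\chi:D\to\overline\Z^{\times}$. Through $\chi$, the ring $\mathcal O$ becomes a cyclic $\Z D$-module. Set $\Omega=\Lambda/D$ and
\[B=\Z\Lambda\otimes_{\Z D}\mathcal O=\bigoplus_{\omega\in\Omega}B_\omega.\]
Then $B$ is a cyclic $\Z\Lambda$-module, and its additive group is countable and torsion-free. Each summand $B_\omega$ can be identified with $\mathcal O$ in such a way that $\tau\in D$ acts as multiplication by $\chi(2^i\tau)$, for an integer $i$ depending only on $\omega$. We write $B^j$ for the direct sum of $j$ copies of $B$.

The first vanishing theorem adapts the argument of Yu.~Nesterenko and A.~Suslin \cite{NS} for rings with many units.

\begin{proposition}\label{units}
For every $j\geq0$, the projection $B^j\rtimes\Lambda\to\Lambda$ induces an isomorphism on integral homology.
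\end{proposition}

\begin{proof}
By two applications of the LHS spectral sequence, it suffices to show that $H_*(D,\bigwedge^q(B^j))=0$ for $q>0$. In view of Proposition \ref{std}(i), we need only annihilate a given finite subset of $(B^j)^{\otimes q}$ by an element of $\Z D$ of augmentation $1$.

Such a subset involves finitely many of the summands $\mathcal O$ of $B^j$. For a sufficiently large integer $s$, the element $2^s\tau$ acts on each of these summands as $\chi(\tau)^n$, where $n$ is a positive integer depending on the summand but not on $\tau$. On a $q$-fold tensor product of these summands it therefore acts as multiplication by $P(\chi(\tau))$, where
\[P:\mathcal O\to\mathcal O^{\otimes q},\qquad P(u)=u^{n_1}\otimes\dots\otimes u^{n_q}.\]
Finitely many maps $P$ occur. Each is polynomial and satisfies $P(0)=0$. Choose $m$ larger than all their degrees.

Let $J$ range over the nonempty subsets of $\{1,\dots,m\}$, and let $\theta$ be a root of the monic integer polynomial
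\[\prod_J\Bigl(\sum_{i\in J}t^i\Bigr)-1.\]
Then each $u_J=\sum_{i\in J}\theta^i$ is a unit of $\overline\Z$, so $u_J=\chi(\tau_J)$ for some $\tau_J\in D$. Using brackets for the basis elements of $\Z D$, put
\[\rho=\sum_J(-1)^{|J|+1}[2^s\tau_J].\]
The augmentation of $\rho$ is $1$. On each of the tensor products above, $\rho$ acts as multiplication by
\[\sum_J(-1)^{|J|+1}P(u_J)=\pm\,\Delta_\theta\Delta_{\theta^2}\cdots\Delta_{\theta^m}P(0)=0.\qedhere\]
\end{proof}

The ring $\overline\Z$ is the union of a chain of rings of integers, starting with $\Z$, each an additive direct summand of the next. So there is an additive map $\mathcal O\to\Z$ taking $1$ to $1$. For each $\omega\in\Omega$ we may thus fix a homomorphism $x_\omega:B\to\Z$ that vanishes on all the summands other than $B_\omega$, and an element $b_\omega\in B_\omega$ with $x_\omega(b_\omega)=1$.

Let $h:\Lambda\to\Z$ be the first coordinate of the epimorphism $\Lambda\to\Z^k$. It factors through $\Omega$, and we call $h(\omega)$ the \emph{height} of $\omega$. Write $B_{>n}$ for the sum of the $B_\omega$ of height greater than $n$, and $B_{\leq n}$ for the sum of the others.

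Now let $G$ be any group equipped with an epimorphism onto $\Lambda$, and put
\[G^\sharp=B\rtimes G.\]
If $G$ is finitely generated, then so is $G^\sharp$, because $B$ is cyclic. For a $\Z G$-module $M$, the functions $f:B\to M$ form a $\Z G^\sharp$-module under the rules
\[(bf)(y)=f(y+b),\qquad(gf)(y)=g\,f(g^{-1}y)\qquad(b\in B,\ g\in G).\]
If $f$ is fixed by $B_{>n}$, then $gf$ is fixed by $B_{>n+h(g)}$. Hence the functions that are fixed by $B_{>n}$ for some $n$ form a submodule $\mathcal F(M)$. We identify $M$ with the submodule of constant functions.

\begin{definition}
A $\Z G^\sharp$-submodule $I$ of $\mathcal F(M)$ is \emph{ample} if it contains $M$ and is closed under pointwise multiplication by each of the functions $x_\omega$.
\end{definition}

For example, $\mathcal F(M)$ itself is ample. Our second vanishing theorem is a linear relative of the arguments with commuting conjugates in \cite{Ma} and \cite{BDH}. It rests on the following observation.

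\begin{lemma}\label{poly}
Let $\mathcal P$ be a polynomial ring over $\Z$ in infinitely many variables, and let $F$ be a polynomial map from the additive group of $\mathcal P$ to an abelian group. If $F$ is invariant under the substitution $x\mapsto x+1$ for every variable $x$, then $F$ is constant.
\end{lemma}

\begin{proof}
Suppose that $F$ has degree at most $q$, where $q\geq1$. Then the function $\Delta_{f_1}\cdots\Delta_{f_q}F$ is constant. Its value $C(f_1,\dots,f_q)$ is additive in each $f_i$, and is unchanged when one of the substitutions is applied to all the $f_i$. Choose a variable $x$ that occurs in none of them. Then
\[C(xf_1,f_2,\dots,f_q)=C\bigl((x+1)f_1,f_2,\dots,f_q\bigr),\]
so $C(f_1,\dots,f_q)=0$. Thus $F$ has degree at most $q-1$, and the lemma follows by induction.
\end{proof}

\begin{proposition}\label{vanish}
Let $I$ be an ample submodule of $\mathcal F(M)$, and let $V$ be an abelian group with trivial $B$-action. Then
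\[H_*\bigl(B,\,H_q(K(I,m),V)\bigr)=0\qquad\text{for all }m,q\geq1.\]
\end{proposition}

\begin{proof}
Write $\Phi(A)=H_q(K(A,m),V)$. This functor commutes with direct limits, and $\Phi(0)=0$. Since $K(-,m)$ preserves products, the cross-effect of $\Phi$ in $q+1$ variables is the $q$th homology of a smash product of $q+1$ connected spaces. Such a smash product is $q$-connected, so $\Phi$ is polynomial.

Let $I_n$ be the set of elements of $I$ fixed by $B_{>n}$. These are $B$-submodules, and $I$ is their ascending union. Consequently a given class $\zeta\in H_p(B,\Phi(I))$ is the image of a class $\zeta_n\in H_p(B_{\leq n},\Phi(I_n))$ for some $n$.

Let $\mathcal P$ be the polynomial ring in the infinitely many functions $x_\omega$ with $h(\omega)>n$. For $f\in\mathcal P$, multiplication by $f$ is a homomorphism $\mu_f:I_n\to I$ of $B_{\leq n}$-modules. Let $F(f)\in H_p(B,\Phi(I))$ be the image of $\zeta_n$ under the map induced by $\Phi(\mu_f)$ and the inclusion $B_{\leq n}\to B$. As $\mu_f$ is additive in $f$ and $\Phi$ is polynomial, $F$ is a polynomial map.

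Suppose that $h(\omega)>n$. Then $b_\omega$ fixes $I_n$ and acts on $\mathcal P$ by the substitution $x_\omega\mapsto x_\omega+1$. Hence $\mu_{b_\omega f}=b_\omega\circ\mu_f$. By Proposition \ref{std}(i), $b_\omega$ acts trivially on $H_p(B,\Phi(I))$, and so $F(b_\omega f)=F(f)$. Lemma \ref{poly} now yields
\[\zeta=F(1)=F(0)=0.\qedhere\]
\end{proof}

For Theorem A we need ample modules that are finitely generated. Storing countably many elements in a single function is a device familiar from \cite{Ha} and \cite{NN}. Here, as in Lemma \ref{module}, the function must also store multiples of itself.

\begin{lemma}\label{cyclic}
Suppose that $\Lambda=\Lambda_3$ and that $M$ is countable. Then $\mathcal F(M)$ has a cyclic ample submodule.
\end{lemma}

\begin{proof}
List the elements of $M$ as $v_1,v_2,\dots$, allowing repetitions. List the functions $gx_\omega$, for $g\in\Lambda$ and $\omega\in\Omega$, as $\xi_1,\xi_2,\dots$. Since $k=3$, infinitely many elements of $\Omega$ have height zero. Choose distinct such elements $\alpha_1,\beta_1,\alpha_2,\beta_2,\dots$.

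Each $\xi_m$ depends on only one summand of $B$. So we may choose $g_m\in G$, with $h(g_m)$ sufficiently negative, such that
\begin{equation}\label{shift}
g_m(\xi_mf)\text{ is fixed by }B_{>-1}\text{ whenever }f\text{ is fixed by }B_{>0}.
\end{equation}
For $y\in B$, let $y^-$ be its component in $B_{\leq-1}$. Define $w:B\to M$ by
\[w(y)=\sum_mx_{\alpha_m}(y)\,v_m+\sum_{m\,:\,x_{\beta_m}(y)\neq0}x_{\beta_m}(y)\,\xi_m(g_m^{-1}y^-)\,g_mw(g_m^{-1}y^-).\]
Both sums have only finitely many nonzero terms. If $x_{\beta_m}(y)\neq0$, then $g_m^{-1}y^-$ has fewer nonzero components in $\bigoplus B_\omega$ than $y$ has. The formula therefore defines $w$ by induction on the number of nonzero components.

The right-hand side does not involve the components of $y$ of positive height. Thus $w$ is fixed by $B_{>0}$. By (\ref{shift}), the function $g_m(\xi_mw)$ takes the same value at $y$ as at $y^-$, so that
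\[w=\sum_mx_{\alpha_m}v_m+\sum_mx_{\beta_m}\cdot g_m(\xi_mw).\]
Using (\ref{shift}) once more, we obtain
\[(b_{\alpha_m}-1)w=v_m,\qquad(b_{\beta_m}-1)w=g_m(\xi_mw).\]
Hence the submodule $I$ generated by $w$ contains $M$ and every $\xi_mw$.

Finally, let $\gamma\in G^\sharp$ and $\omega\in\Omega$. The function $\gamma^{-1}x_\omega$ is the sum of some $\xi_m$ and an integer constant. Therefore
\[x_\omega\cdot\gamma w=\gamma\bigl((\gamma^{-1}x_\omega)\cdot w\bigr)\in I,\]
and $I$ is ample.
\end{proof}

\section{Realization and embedding}

We now prove Theorems A, B and C. The notation of Section 3 remains in force.

Let $Y$ be a connected space whose fundamental group $G$ is equipped with an epimorphism onto $\Lambda$. Denote by $Y^\sharp\to Y$ the pullback of the fibration
\[K(B\rtimes\Lambda,1)\longrightarrow K(\Lambda,1).\]
It has fibre $K(B,1)$ and admits a section. Hence $\pi_1(Y^\sharp)=G^\sharp$, and $\pi_i(Y^\sharp)=\pi_i(Y)$ for $i\geq2$. The next result removes the lowest of the higher homotopy groups of $Y^\sharp$, at the cost of a contribution one dimension further down.

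\begin{proposition}\label{trade}
Let $n\geq2$, and assume that $\pi_i(Y)=0$ for $1<i<n$. Then there are a connected space $Y'$, a map $Y'\to Y^\sharp$ and a $\Z G^\sharp$-module $A$ with the following properties.

{\rm (i)} The map induces isomorphisms on homology with coefficients in every $\Z G$-module.

{\rm (ii)} The map induces isomorphisms on $\pi_i$ for $i\neq n-1,n$. Furthermore, $\pi_n(Y')=0$, and $\pi_{n-1}(Y')\to\pi_{n-1}(Y^\sharp)$ is surjective with kernel $A$.

{\rm (iii)} If $\pi_n(Y)$ is torsion-free, then so is $A$.

{\rm (iv)} If $\Lambda=\Lambda_3$ and both $G$ and $\pi_n(Y)$ are countable, then $A$ is a cyclic module.
\end{proposition}

\begin{proof}
Put $M_0=\pi_n(Y)$. Let $\kappa\in H^{n+1}(G,M_0)$ be the image of the identity map of $M_0$ in the sequence of Proposition \ref{std}(iii). Embed $M_0$ in the coinduced module $\Hom_\Z(\Z G,M_0)$, whose cohomology vanishes in positive degrees. There, a cocycle representing $\kappa$ becomes the coboundary of a cochain defined on $G^n$. Let $M$ be the submodule generated by $M_0$ and the values of this cochain. Then $\kappa$ maps to zero in $H^{n+1}(G,M)$. By Proposition \ref{std}(iii), the inclusion $M_0\to M$ comes from a class in $H^n(Y,M)$.

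Choose an ample submodule $I$ of $\mathcal F(M)$. Under the hypotheses of (iv), $M$ is countable, and we take $I$ to be cyclic by Lemma \ref{cyclic}. Set $A=I/M_0$; then (iv) holds. Evaluating first at $0\in B$ and then at $1\in G$ retracts the additive group of $I$ onto $M_0$. Moreover, that group lies in a product of copies of $M_0$. This gives (iii).

The class found above determines a class $\iota\in H^n(Y^\sharp,I)$ whose restriction to $\pi_n(Y^\sharp)$ is the inclusion $M_0\to I$. Let $Y'\to Y^\sharp$ be the fibration with fibre $K(I,n-1)$ and twisted $k$-invariant $\iota$ (see \cite{Ro}). Explicitly, $\iota$ is represented by a map
\[Y^\sharp\longrightarrow EG^\sharp\times_{G^\sharp}K(I,n)\]
over $K(G^\sharp,1)$, and $Y'$ is the pullback of the fibrewise path space. The group $G^\sharp$ acts on the homology of the fibre through its action on $I$. Up to sign, the connecting map $\pi_n(Y^\sharp)\to I$ is the inclusion of $M_0$. The homotopy exact sequence now gives (ii).

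Let $V$ be a $\Z G$-module, and write $W_q=H_q(K(I,n-1),V)$. For $q>0$ we have $H_*(B,W_q)=0$ by Proposition \ref{vanish}. The Serre spectral sequence of $Y^\sharp\to Y$ then shows that $H_*(Y^\sharp,W_q)=0$. So the Serre spectral sequence of $Y'\to Y^\sharp$ with coefficients in $V$ is concentrated in the row $q=0$, which proves (i).
\end{proof}

Each use of Proposition \ref{trade} introduces a new copy of $B$, and the following notion keeps track of these copies.

\begin{definition}
Let $X$ be a connected space with fundamental group $\pi$. A map
\[f:Y\longrightarrow X\times K(B^j\rtimes\Lambda,1)\]
from a connected space is \emph{good} if it is surjective on fundamental groups and induces isomorphisms on homology with coefficients in every $\Z[\pi\times\Lambda]$-module. The \emph{kernel} of $f$ is the kernel of the induced map of fundamental groups.
\end{definition}

\begin{lemma}\label{good}
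If $f$ is good, then so is the induced map
\[f^\sharp:Y^\sharp\longrightarrow X\times K(B^{j+1}\rtimes\Lambda,1),\]
and $f^\sharp$ has the same kernel as $f$.
\end{lemma}

\begin{proof}
The source and target of $f^\sharp$ are obtained from those of $f$ by pulling back the same split fibration over $K(\Lambda,1)$. This gives the assertions about fundamental groups. If $V$ is a $\Z[\pi\times\Lambda]$-module, then so is $H_q(B,V)$ for every $q$. Hence $f$ induces an isomorphism between the $E^2$-pages of the two Serre spectral sequences with coefficients in $V$.
\end{proof}

\begin{proof}[{\bf Proof of Theorems A and B}]
Take $\Lambda=\Lambda_3$ for Theorem A and $\Lambda=\Lambda_1$ for Theorem B. We start from the identity map of $X\times K(\Lambda,1)$, which is good and has trivial kernel.

Suppose that we have a good map with source $Y$, and that $\pi_n(Y)$ is the lowest nontrivial higher homotopy group of $Y$. Apply Proposition \ref{trade} successively in dimensions $n,n-1,\dots,2$. Part (ii) of that proposition shows that each application leaves the hypothesis of the next one satisfied. By part (i) and Lemma \ref{good}, we have a good map after each step. At the end of this round the groups $\pi_2,\dots,\pi_n$ are trivial, and the higher homotopy groups are unchanged. The kernel changes only at the last step, where it is extended by an abelian normal subgroup.

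After at most $r$ rounds we reach a good map
\[K(G,1)\longrightarrow X\times K(B^j\rtimes\Lambda,1)\]
whose kernel is solvable of derived length at most $r$. By Proposition \ref{units} and the definition of a base group, $K(B^j\rtimes\Lambda,1)\to\T^k$ induces an isomorphism on integral homology. Its product with the identity of $X$ therefore induces isomorphisms with coefficients in every $\Z\pi$-module. So $G$ models $X\times\T^k$. The derived length of $B^j\rtimes\Lambda$ is at most three if $\Lambda=\Lambda_1$, and at most six if $\Lambda=\Lambda_3$. This gives the stated bounds and proves Theorem B.

In Theorem A the initial fundamental group $\pi\times\Lambda_3$ is finitely generated, and the initial homotopy groups are countable. Each step replaces the fundamental group $H$ either by $H^\sharp$ or by an extension of a cyclic module by $H^\sharp$. The only new higher homotopy group that a step can create is a cyclic module over $H^\sharp$. So both properties persist, Proposition \ref{trade}(iv) applies throughout, and $G$ is finitely generated. Finally, $\Lambda$ and $B$ are torsion-free, so the last assertion of Theorem A follows from Proposition \ref{trade}(iii).
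\end{proof}

Applying the theorems to a Postnikov section, we obtain a statement about arbitrary spaces.

\begin{corollary}\label{range}
Let $X$ be a connected CW complex with solvable fundamental group, and let $n\geq1$. Then there is a solvable group whose homology and cohomology agree in degrees at most $n$ with those of $X\times\T^1$, compatibly with cup products and cohomology operations. If $X$ is countable and $\pi_1(X)$ is finitely generated, then the same holds for $X\times\T^3$ with a finitely generated solvable group.
\end{corollary}

\begin{proof}
The map from $X$ to its $n$th Postnikov section is $(n+1)$-connected. Apply Theorem B or Theorem A to that section.
\end{proof}

The embedding theorem needs only split extensions by ample modules.

\begin{proof}[{\bf Proof of Theorem C}]
Take $X$ to be a point. We prove by induction on $l$ that there is a good map
\[K(G,1)\longrightarrow K(B^l\rtimes\Lambda,1)\]
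whose kernel has derived length at most $l$ and contains $S$. We also prove that $G$ can be chosen finitely generated if $\Lambda=\Lambda_3$ and $S$ is countable. The theorem then follows from Proposition \ref{units} and Lemma \ref{base}.

For $l=0$, take $G=\Lambda$. For $l>0$, let $A$ be the last nontrivial term of the derived series of $S$. Put $Q=S/A$, and let $H$ be the group provided for $Q$ by the inductive hypothesis. By the Kaloujnine--Krasner theorem, $S$ embeds in the unrestricted wreath product $A^Q\rtimes Q$, compatibly with the projections to $Q$. A choice of coset representatives for $Q$ in $H$ embeds $A^Q$ in $A^H$ as a $\Z Q$-module. So $S\leq M\rtimes Q$ for some $\Z H$-submodule $M$ of $A^H$. If $S$ and $H$ are countable, we can take $M$ to be countable.

Let $I$ be an ample submodule of $\mathcal F(M)$, chosen to be cyclic in the finitely generated case. Set $G=I\rtimes H^\sharp$. By Proposition \ref{vanish} with $m=1$ and the LHS spectral sequence, $G\to H^\sharp$ induces isomorphisms on homology with coefficients in every $\Z H$-module. Together with Lemma \ref{good}, this shows that $G\to B^l\rtimes\Lambda$ defines a good map. Its kernel is the semidirect product of $I$ with the previous kernel. It therefore contains $S$ and has derived length at most $l$.
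\end{proof}

We close with two instances of Theorem A and a remark on its hypotheses.

\begin{example}
Take $X=\mathbb{CP}^\infty$. We obtain a finitely generated torsion-free solvable group $G$, of derived length at most seven, with
\[H^*(G,\Z)\cong H^*(\T^3,\Z)\otimes\Z[u],\qquad\deg u=2.\]
Its cohomology ring is Noetherian, yet it has nonzero rational homology in every degree.
\end{example}

\begin{example}
Let $A$ be any countable abelian group, and let $n\geq2$. Then $K(A,n)\times\T^3$ is modelled by a finitely generated solvable group of derived length at most seven. This bound depends on neither $A$ nor $n$. Consequently every nonzero cohomology operation defined on $H^n(-,A)$ is already nonzero on some finitely generated solvable group of derived length at most seven.
\end{example}

\begin{remark}
The coefficients in Theorems A and B cannot be allowed to vary along the torus. Suppose that $K(G,1)\to X\times\T^k$ induced an isomorphism on homology with coefficients in $\Z[\pi\times\Z^k]$. The kernel of $G\to\pi\times\Z^k$ would then have the homology of the universal cover of $X$, and so would be perfect. If it were also solvable, it would be trivial, and $X$ would be aspherical.
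\end{remark}

\end{document}
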